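# Partition oracles without a degree bound, and the complexity of testing colorings of minor-free graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A partition oracle gives local access to a decomposition of a graph that cuts only an $\varepsilon$ fraction of the edges. For minor-free graphs of maximum degree $d$, Kumar, Seshadhri and Stolman (FOCS 2021) obtained oracles that run in time $\mathrm{poly}(d/\varepsilon)$, and hence efficient testers for properties such as $k$-colorability. Without a degree bound, the known query complexities on planar graphs are doubly exponential in $1/\varepsilon$ for bipartiteness and of tower type for 3-colorability. Esperet and Norin (ICALP 2022) asked whether these can be made polynomial.

We remove the degree bound. Every proper minor-closed family has an oracle that names the anchor of a vertex's piece in time $\mathrm{poly}(1/\varepsilon)$, whatever the degrees. The pieces have diameter $\mathrm{poly}(1/\varepsilon)$ in the input graph, and their volume is, in expectation, at most $\mathrm{poly}(1/\varepsilon)$ times the degree of the anchor. The oracle is based on the highest-degree vertex of a short random walk.

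We then answer the question for both properties. Bipartiteness of arbitrary minor-free graphs is testable with $\mathrm{poly}(1/\varepsilon)$ random neighbor queries. Testing 3-colorability of planar graphs takes $\exp(\varepsilon^{-\Theta(1)})$ queries, and the lower bound holds even for two-sided error. More generally, testing $H$-colorability on minor-free graphs is polynomial when $H$ is bipartite and single-exponential otherwise.

## 1 Introduction

Sublinear algorithms for planar graphs, and for minor-closed families in general, are well understood when degrees are bounded. Such a graph breaks into pieces of constant size once a small fraction of its edges is deleted. Hassidim, Kelner, Nguyen and Onak [HKNO09] showed that the pieces can be computed locally, by a procedure they called a *partition oracle*. Kumar, Seshadhri and Stolman [KSS21] brought its running time down to $\mathrm{poly}(d/\varepsilon)$, where $d$ is the maximum degree.

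Planar graphs can, however, have degrees as large as $n-1$. Vertices of high degree cannot be discarded, since they may touch every edge, as in $K_{2,n-2}$. Their neighborhoods are also too large to read. Extending the theory to such graphs has been a standing goal of the area [CMOS11, CS19, EN22].

Let $G=(V,E)$ be a simple graph with $V=[n]$ and $m$ edges. An algorithm may ask for the degree of a vertex or for its $i$th neighbor. We write $\mathrm{vol}(S)=\sum_{v\in S}\deg(v)$.

A star shows what an oracle can promise in this setting. Some piece must have volume comparable to the largest degree, so the oracle cannot list it. We ask instead for a nearby vertex that labels the piece and accounts for its size.

**Definition 1.1.** Consider a deterministic procedure with query access to $G$ and random access to a random seed $R$. Given $v$, it outputs a vertex $a(v)$, called the *anchor* of $v$, and a walk in $G$ from $v$ to $a(v)$. Delete all edges $uv$ with $a(u)\neq a(v)$. The remaining components are the *pieces*, and $P(v)$ is the piece containing $v$. The procedure is an *$(\varepsilon,T)$-degree-free partition oracle* for a family if the following hold for every $G$ in the family.

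1. (Consistency) The output depends only on $G$, $R$, $\varepsilon$ and $v$.
2. (Cut bound) With probability at least $2/3$, at most $\varepsilon m$ edges join different pieces.
3. (Size bound) Every non-isolated $v$ satisfies $\mathbf E\big[\mathrm{vol}(P(v))/\deg(a(v))\big]\le T$.
4. (Running time) Every call takes time at most $T$.

Two calls decide whether an edge is cut. Any two vertices of a piece are within distance $2T$ in $G$. Our main result is that $T$ need not depend on the degrees.

**Theorem 1.2.** *Every proper minor-closed family has an $(\varepsilon,\mathrm{poly}(1/\varepsilon))$-degree-free partition oracle.*

When all degrees are at most $d$, a breadth-first search turns this into an oracle that lists the pieces in time $d\cdot\mathrm{poly}(1/\varepsilon)$ (Section 7.1). This recovers the main theorem of [KSS21]. Unlike theirs, our exponent grows with the excluded minor: for $K_h$-minor-free graphs we get $T=\widetilde O(\varepsilon^{-8h-4})$. We have not optimized it.

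### 1.1 Consequences

A graph is *$\varepsilon$-far* from a property if more than $\varepsilon n$ edges must be changed to obtain the property. A tester must accept graphs with the property and reject $\varepsilon$-far graphs, each with probability at least $2/3$. It is *one-sided* if it always accepts graphs with the property. The input is promised to lie in a given family. Our testers use only *random neighbor queries*, which return a uniformly random neighbor of a given vertex.

Czumaj, Monemizadeh, Onak and Sohler [CMOS11] tested bipartiteness of arbitrary planar graphs with $2^{2^{\mathrm{poly}(1/\varepsilon)}}$ queries. Esperet and Norin [EN22] tested 3-colorability with a number of queries given by a tower of height $\mathrm{poly}(1/\varepsilon)$. They asked whether $\mathrm{poly}(1/\varepsilon)$ queries suffice for these two properties. For the first, they do.

**Theorem 1.3.** *On every proper minor-closed family, bipartiteness has a one-sided tester that uses $\mathrm{poly}(1/\varepsilon)$ random neighbor queries and $\mathrm{poly}(1/\varepsilon)$ time.*

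For the second they do not, but a single exponential is enough. We prove this for all homomorphism problems. For a fixed loopless graph $H$, an *$H$-coloring* of $G$ is a map $V\to V(H)$ that sends edges to edges.

**Theorem 1.4.** *Let $H$ be non-bipartite.*

1. *On every proper minor-closed family, $H$-colorability has a one-sided tester that uses $\exp(\mathrm{poly}(1/\varepsilon))$ random neighbor queries.*
2. *There are a proper minor-closed family and a constant $c>0$ such that, for all small $\varepsilon$ and all $n\ge n_0(\varepsilon)$, every tester for $H$-colorability on this family needs $\exp(\varepsilon^{-c})$ queries. This holds for adaptive two-sided testers with degree, neighbor and adjacency queries. For $H=K_3$, the family can be taken to be the planar graphs.*

If $H$ is bipartite and has an edge, then $H$-colorability is bipartiteness. The two theorems therefore give a dichotomy, whose dividing line is that of the Hell–Nešetřil theorem [HN90]. The powers of $1/\varepsilon$ in the two parts of Theorem 1.4 do not match.

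The same construction shows that, for testers polynomial in $1/\varepsilon$, a nearly linear dependence on $d$ is unavoidable.

**Theorem 1.5.** *For every $\gamma>0$ there is a constant $C'$ such that, for infinitely many $n$, testing 3-colorability of $n$-vertex planar graphs with $\varepsilon=(\log n)^{-C'}$ needs $n^{1-\gamma}$ queries. Consequently, for no $\gamma>0$ is there a tester that uses $d^{1-\gamma}\,\mathrm{poly}(1/\varepsilon)$ queries.*

### 1.2 Related work

For bounded degree, the testability of minor-closed properties is due to Benjamini, Schramm and Shapira [BSS08]. The oracle of [HKNO09] was made quasi-polynomial by Levi and Ron [LR15] and polynomial in [KSS21]. Kumar, Lahiri and Seshadhri [KLS26] reduced the randomness it needs. We take from [KSS21] the notion of an anchor, and the description of pieces as connected sets with a common anchor.

Without a degree bound, Czumaj and Sohler [CS19] proved that subgraph-freeness is testable on minor-free graphs, and [EN22] extended this to all monotone properties. Levi and Shoshan [LS21] obtained $\mathrm{poly}(1/\varepsilon)$-query algorithms for Hamiltonicity and sparse spanning subgraphs, by running the oracle of [KSS21] on the vertices of low degree. Outerplanar graphs have locally computable decompositions with at most one high-degree vertex per piece [BKN16, PY26]. As Peng and Yu [PY26] point out, $K_{2,n-2}$ rules these out for planar graphs.

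Low-diameter decompositions of minor-free graphs go back to Klein, Plotkin and Rao [KPR93], and they have fast distributed constructions (see [Cha23]). A distributed algorithm hears from all neighbors in each round, so these constructions do not give query bounds independent of the degree.

For general bounded-degree graphs, Bogdanov, Obata and Trevisan [BOT02] used limited independence to prove a linear lower bound for testing 3-colorability. Fei [Fei25] extended it to all constraint satisfaction problems of unbounded width using universal algebra. Our lower bound uses both of these ideas. It needs different instances, because minor-free graphs of bounded degree are easy to test.

## 2 Main Ideas

The analysis in [KSS21] uses the fact that a short random walk in a bounded-degree minor-free graph is concentrated on few vertices. This fails without a degree bound. After two steps from a leaf of a star, the walk is uniform on all the leaves.

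**Recording the top of the walk:** Order the vertices, and record only the largest vertex that the walk visits. We call it the *top*. Minor-free graphs have polynomial weak coloring numbers [HOQRS17]. This means that, in a suitable order, the walks of length $\ell$ from a given vertex have only $\mathrm{poly}(\ell)$ possible tops. So the top is concentrated even when the endpoint is not.

**An order that can be computed:** That order is constructed globally, and the oracle has no access to it. We show that the order by degree is almost as good. The reason is that a stationary walk visits each vertex in proportion to its degree. A vertex therefore cannot account for a noticeable share of the visits to many vertices of larger degree.

**Why neighbors agree:** Let $\mu_v$ be the distribution of the top of a walk from $v$. By reversibility, the starting vertex rarely affects the top. Hence $\mu_v$ is close to the average of $\mu_u$ over the neighbors $u$ of $v$. Averaging distributions that differ increases entropy, while concentration and stationarity leave little room for an increase. So $\mu_u$ and $\mu_v$ are close for most edges $uv$. This adapts the entropy method for harmonic functions [KV83, BDKY15]. Each vertex then samples its anchor from $\mu_v$, and min-wise hashing [Bro97] makes neighbors take the same sample.

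**Two colors versus three:** A 2-coloring is determined by the parities of the walks to the anchors, so the anchors expose odd cycles. Three colors are enough to simulate computation. We share a secret recursively down a tree, and give every level of the tree the same number of edges. The secret is then expensive to change, although exponentially many leaves must be read to learn it. Making the levels near the root this heavy is where large degrees are needed.

### 2.1 Outline of sections

Section 3 describes the oracle and states two theorems about tops of walks. Section 4 deduces Theorem 1.2 from them. They are proved in Sections 5 and 6. Section 7 contains the algorithmic applications, and Section 8 contains the lower bounds.

## 3 The partition and its local computation

Fix $h\ge4$ such that no graph in the family has a $K_h$ minor. Constants may depend on $h$. There is a constant $\alpha\ge1$ such that every subgraph of $G$ on $n'$ vertices has at most $\alpha n'$ edges [Mad67]. An isolated vertex is its own anchor, and we ignore such vertices in Sections 3–6.

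We use the following parameters.

- $\delta\in(0,1/100]$: the accuracy.
- $\ell=\lceil C_h\,\delta^{-4}\ln^2(1/\delta)\rceil$: the bound on the walk length.
- $W=\binom{\ell+h-2}{h-2}(h-3)(2\ell+1)$: the bound on the number of tops.
- $\rho$: the probability threshold. It is $\delta^2/(\ell W^2)$ for the oracle and $\delta/W$ for the bipartiteness tester.
- $N=\lceil\rho^{-1}\delta^{-2}\rceil$: the number of walks per vertex.

Put $\Lambda=1+\ln(1+1/\rho)$. Since $\Lambda=O(\log(\ell/\delta))$, we can choose the constant $C_h$ so that, for both values of $\rho$,
$$3\Lambda/\sqrt\ell\le\delta^2. \tag{1}$$

### 3.1 Tops of short walks

Let $X_0,X_1,\dots$ be simple random walk on $G$. It is reversible with respect to $\pi(v)=\deg(v)/2m$. A *short walk* is $X_0,\dots,X_\tau$, where $\tau$ is independent and uniform in $\{0,\dots,\ell-1\}$. For probability vectors, write $\mathrm{TV}(f,g)=\sum_w(f(w)-g(w))_+=\frac12\|f-g\|_1$.

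**Definition 3.1.** Fix a linear order $\prec$ on $V$. The *top* of a walk is its largest vertex. Let $\mu_v$ be the distribution of the top of a short walk from $v$, and let
$$s(v)=\sum_{w:\ \mu_v(w)\le\rho}\mu_v(w).$$
The order is *predictable* if $\mathbf E_{v\sim\pi}[s(v)]\le2\delta$.

The *degree order* sorts the vertices by increasing degree and breaks ties by id. A short walk has at most $\ell$ vertices, so for every order and every $w$,
$$\sum_v\pi(v)\mu_v(w)\le\ell\,\pi(w). \tag{2}$$

The analysis rests on two theorems, whose proofs we defer.

**Theorem 3.2.** *Let $G$ be $K_h$-minor-free.*

1. *For $\rho=\delta/W$, some order is predictable.*
2. *For $\rho=\delta^2/(\ell W^2)$, the degree order is predictable.*

**Theorem 3.3.** *For every graph and every predictable order, a uniformly random edge $uv$ satisfies $\mathbf E[\mathrm{TV}(\mu_u,\mu_v)]\le5\delta$.*

### 3.2 The procedure findAnchor

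The seed $R$ has a separate block for each vertex, which drives the walks started from that vertex. It also gives each *token* $(w,i)\in V\times[N]$ an independent uniform *rank* in $[0,1]$. The following procedure is defined for any order. The oracle runs it with the degree order.

> **findAnchor$(v,R)$**
>
> 1. Run $N$ independent short walks from $v$, using the block of $v$. Let $n_v(w)$ be the number of them with top $w$.
> 2. Let $S_v=\{(w,i):1\le i\le n_v(w)\}$. Find the token $(w,i)$ of least rank in $S_v$. Call $w$ the *candidate* of $v$.
> 3. If $n_v(w)\ge\rho N/2$, output $a(v)=w$, together with the first walk whose top is $w$, stopped on reaching $w$.
> 4. Otherwise *discard* the candidate, and output $a(v)=v$ with the walk of length zero.

Write $p_v(w)=n_v(w)/N$. Given the walks, the candidate of $v$ has distribution $p_v$.

## 4 Proving the cut bound and the size bound

We first bound the sampling error.

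**Claim 4.1.** *For every $v$, both $\mathbf E[\mathrm{TV}(\mu_v,p_v)]$ and the probability that $v$ discards its candidate are at most $s(v)+\delta$.*

*Proof.* Let $Z=\sum_{w:\mu_v(w)>\rho}|p_v(w)-\mu_v(w)|$. Each $p_v(w)$ has mean $\mu_v(w)$ and variance at most $\mu_v(w)/N$. Therefore
$$\mathbf E[Z]\le\sum_{w:\mu_v(w)>\rho}\sqrt{\mu_v(w)/N}\le\frac1{\sqrt{\rho N}}\le\delta.$$
The first bound follows from $\mathrm{TV}(\mu_v,p_v)\le s(v)+Z$.

Given the walks, the probability of discarding is $\sum_{w:p_v(w)<\rho/2}p_v(w)$. The terms with $\mu_v(w)\le\rho$ contribute at most $s(v)$ in expectation. Every other term satisfies $p_v(w)\le\mu_v(w)-p_v(w)$, so these terms contribute at most $Z$. ∎

**Theorem 4.2.** *For a predictable order, the expected number of edges $uv$ with $a(u)\ne a(v)$ is at most $28\delta m$.*

*Proof.* Fix an edge $uv$ and all the walks. The two candidates agree if the token of least rank in $S_u\cup S_v$ lies in $S_u\cap S_v$. So they differ with probability at most
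$$\frac{|S_u\triangle S_v|}{N}=2\,\mathrm{TV}(p_u,p_v).$$

Now let $uv$ be a uniformly random oriented edge, so that each endpoint has distribution $\pi$. By the triangle inequality, Theorem 3.3 and Claim 4.1, the candidates differ with probability at most $2(3\delta+5\delta+3\delta)=22\delta$. Each endpoint discards with probability at most $3\delta$. ∎

**Claim 4.3.** *For the degree order, every $v$ satisfies $\mathbf E[\mathrm{vol}(P(v))/\deg(a(v))]\le2+2\ell/\rho$.*

*Proof.* Condition on the ranks and on the walks from $v$. This fixes $w=a(v)$, and $\deg(v)\le\deg(w)$.

Every $u\in P(v)\setminus\{v,w\}$ has $p_u(w)\ge\rho/2$. The walks from $u\neq v$ are independent of the conditioning, so this event has probability at most $2\mu_u(w)/\rho$ by Markov's inequality. By (2), the conditional expectation of $\mathrm{vol}(P(v))$ is at most
$$2\deg(w)+\frac2\rho\sum_u\deg(u)\mu_u(w)\le\Big(2+\frac{2\ell}\rho\Big)\deg(w).\qquad∎$$

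*Proof (of Theorem 1.2).* Run findAnchor with the degree order, $\delta=\varepsilon/100$ and $\rho=\delta^2/(\ell W^2)$. Truncate the ranks to $O(\log N)$ bits, and break ties lexicographically. With enough bits, a tie among the at most $2N$ tokens of an edge has probability at most $\delta$.

*Consistency:* The output is a function of the graph, the seed, $\varepsilon$ and $v$.

*Cut bound:* By Theorems 3.2 and 4.2, the expected number of cut edges is at most $29\delta m<\varepsilon m/3$, including the effect of ties. Apply Markov's inequality.

*Size bound:* This is Claim 4.3, whose proof does not depend on how the token is chosen.

*Running time:* Operations on vertex ids and neighbor indices have unit cost. A call then takes time $\widetilde O(N\ell)=\widetilde O(\ell^2W^2\delta^{-4})=\widetilde O(\varepsilon^{-8h-4})$. This also dominates $2+2\ell/\rho$. ∎

## 5 Tops of walks in minor-free families

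For a linear order on $V$, let $\mathrm{Reach}(v)$ be the set of vertices $w$ such that some path of length at most $\ell$ joins $v$ to $w$ and has $w$ as its largest vertex. The minimum over all orders of $\max_v|\mathrm{Reach}(v)|$ is the *weak $\ell$-coloring number* of Kierstead and Yang [KY03]. The oracle uses minor-freeness only through the following result.

**Theorem 5.1** (van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and Siebertz [HOQRS17]). *Every $K_h$-minor-free graph has an order in which $|\mathrm{Reach}(v)|\le W$ for all $v$. For planar graphs, this holds with $h=4$ in the formula for $W$.*

Accordingly, Theorems 1.2 and 1.3 hold for every class with polynomially bounded weak coloring numbers.

*Proof (of Theorem 3.2).* Fix the order of Theorem 5.1. The sets $\mathrm{Reach}(v)$ will always refer to this order. The top of a short walk from $v$ lies in $\mathrm{Reach}(v)$, so $s(v)\le\rho W$. This proves part 1.

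For part 2, take a short walk with $X_0\sim\pi$. Let $A$ be its top in the order of Theorem 5.1, and let $B$ be its top in the degree order. We always have
$$A\in\mathrm{Reach}(X_0),\qquad A\in\mathrm{Reach}(B),\qquad\pi(A)\le\pi(B).$$
The second relation comes from the part of the walk between $A$ and $B$.

Call a pair $(a,b)$ *frequent* if $\Pr[A=a,\,B=b]>\delta\pi(b)/W$. For each $b$, at most $W$ pairs $(a,b)$ have positive probability. Hence
$$\Pr[(A,B)\text{ is not frequent}]\le\sum_bW\cdot\frac{\delta\pi(b)}W=\delta.$$

A frequent pair $(a,b)$ has $\pi(b)\ge\pi(a)$, so its probability exceeds $\delta\pi(a)/W$. By (2), $\Pr[A=a]\le\ell\pi(a)$. Thus each $a$ is the first entry of at most $\ell W/\delta$ frequent pairs. Define
$$\mathcal L(v)=\{b:\ (a,b)\text{ is frequent for some }a\in\mathrm{Reach}(v)\}.$$
Then $|\mathcal L(v)|\le\ell W^2/\delta$ and $\Pr[B\notin\mathcal L(X_0)]\le\delta$. For the degree order, we conclude that
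$$\mathbf E[s(X_0)]\le\delta+\rho\cdot\ell W^2/\delta=2\delta.\qquad∎$$

## 6 The proof of Theorem 3.3: neighbors have similar tops

In this section the graph and the order are arbitrary, and $X_0\sim\pi$.

**Lemma 6.1.** *For $t\ge1$, we have $\Pr[X_0\succ X_i\text{ for all }1\le i\le t]\le(t+1)^{-1/2}$.*

*Proof.* Let $\theta(v)$ be the probability of this event given $X_0=v$. Extend the walk to a stationary sequence $(X_i)_{i\in\mathbb Z}$. Let $\mathcal E_i$ be the event that $X_i\succ X_j$ for all $j$ with $0<|j-i|\le t$.

By reversibility, the past and the future are independent copies of the same walk once $X_0$ is given. Thus $\Pr[\mathcal E_0]=\mathbf E[\theta(X_0)^2]$. The events $\mathcal E_0,\dots,\mathcal E_t$ are pairwise disjoint and equally likely. So $\mathbf E[\theta(X_0)^2]\le1/(t+1)$, and Cauchy–Schwarz finishes the proof. ∎

Let $\nu_v$ be the average of $\mu_u$ over the neighbors $u$ of $v$.

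**Lemma 6.2.** $\mathbf E[\mathrm{TV}(\mu_{X_0},\nu_{X_0})]\le3/\sqrt\ell$.

*Proof.* Given $X_0=v$, consider the tops of the three walks
$$(X_0,\dots,X_\tau),\qquad(X_0,\dots,X_{\tau+1}),\qquad(X_1,\dots,X_{\tau+1}).$$
The first has distribution $\mu_v$, and the third has distribution $\nu_v$. The first two distributions are within $1/\ell$ in total variation, because those of $\tau$ and $\tau+1$ are. The last two tops are equal unless $X_0$ exceeds all of $X_1,\dots,X_{\tau+1}$. By Lemma 6.1, averaged over $X_0$, this has probability at most $\ell^{-1}\sum_{t=1}^{\ell}(t+1)^{-1/2}\le2/\sqrt\ell$. ∎

*Proof (of Theorem 3.3).* We use a Lipschitz substitute for negative entropy. Let
$$\psi(x)=(x+\rho)\ln(1+x/\rho),\qquad\Psi(f)=\sum_w\psi(f(w)).$$
On $[0,1]$ we have $0\le\psi'\le\Lambda$ and $\psi''(x)=1/(x+\rho)$. The first fact gives, for probability vectors $f$ and $g$,
$$\Psi(f)-\Psi(g)\le\Lambda\,\mathrm{TV}(f,g). \tag{3}$$
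The second gives, by Taylor's theorem,
$$\psi(x)-\psi(y)-\psi'(y)(x-y)\ge\frac{(x-y)_+^2}{2(x+\rho)}. \tag{4}$$

Set $f=\mu_{X_1}$ and $g=\nu_{X_0}$, and let
$$Z=\sum_w\frac{(f(w)-g(w))_+^2}{f(w)+\rho}.$$
Apply (4) in every coordinate, sum, and take expectations. The linear terms vanish, because $\mathbf E[f\mid X_0]=g$. By stationarity, $\mathbf E[\Psi(\mu_{X_1})]=\mathbf E[\Psi(\mu_{X_0})]$. Now (3), Lemma 6.2 and (1) give
$$\mathbf E[Z]\le2\,\mathbf E[\Psi(\mu_{X_0})-\Psi(\nu_{X_0})]\le6\Lambda/\sqrt\ell\le2\delta^2.$$

The coordinates with $f(w)\le\rho$ contribute at most $s(X_1)$ to $\mathrm{TV}(f,g)$. Over the other coordinates, $\sum(f(w)+\rho)\le2$. By Cauchy–Schwarz, they contribute at most $\sqrt{2Z}$. Since the order is predictable,
$$\mathbf E[\mathrm{TV}(\mu_{X_1},\nu_{X_0})]\le2\delta+\sqrt{2\,\mathbf E[Z]}\le4\delta.$$
Lemma 6.2 and (1) give $\mathbf E[\mathrm{TV}(\nu_{X_0},\mu_{X_0})]\le\delta$. The edge $X_0X_1$ is uniform, so the theorem follows. ∎

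## 7 Proofs of applications

Set $\Delta=8\alpha^2/\varepsilon$. Call a vertex *light* if its degree is at most $\Delta$, and *heavy* otherwise. There are at most $2\alpha n/\Delta$ heavy vertices. Therefore
$$\text{at most }\varepsilon n/4\text{ edges join two heavy vertices.} \tag{5}$$
A map $V\to V(H)$ *violates* an edge if it does not send it to an edge. If $G$ is $\varepsilon$-far from $H$-colorable, then every map violates more than $\varepsilon n$ edges.

### 7.1 Listing the pieces when degrees are bounded

Suppose all degrees are at most $d$, and take $T$ and $\delta$ from the proof of Theorem 1.2. Explore $P(v)$ by breadth-first search, calling findAnchor on each neighbor encountered. If the volume found exceeds $dT/\delta$, stop and return $\{v\}$. Otherwise return $P(v)$.

The answers form a partition into connected sets, and each call takes time $d\cdot\mathrm{poly}(1/\varepsilon)$. By the size bound, the piece of any fixed vertex is broken up with probability at most $\delta$. So the expected number of cut edges is at most $29\delta m+2\delta m<\varepsilon m/3$.

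### 7.2 Testing bipartiteness

Take $\delta=\varepsilon/(200\alpha)$ and $\rho=\delta/W$. As in [GR99, CMOS11], the tester looks for an odd cycle in a union of random walks.

> **testBipartite**
>
> 1. Repeat $\lceil32\alpha^2/\varepsilon^2\rceil$ times: choose a uniform vertex $u$. If $u$ is not isolated, choose a random neighbor $v$, and run $N$ short walks from each of $u$ and $v$.
> 2. Reject if and only if the edges seen contain an odd cycle.

*Proof (of Theorem 1.3).* The tester is one-sided and uses only random neighbor queries. It takes time $\widetilde O(\varepsilon^{-2}N\ell)=\widetilde O(\varepsilon^{-4h-5})$, which is $\widetilde O(\varepsilon^{-21})$ for planar graphs.

Let $G$ be $\varepsilon$-far from bipartite. For the analysis only, draw a seed and run findAnchor at every vertex, using the order from part 1 of Theorem 3.2. Color each vertex by the parity of the length of its output walk. Call an edge *revealing* if its endpoints have the same anchor and the same color. Such an edge forms an odd closed walk together with the output walks of its endpoints.

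For every seed, more than $\varepsilon n$ edges are monochromatic. By Theorem 4.2, the expected number of edges with different anchors is at most $28\delta\alpha n\le\varepsilon n/4$. By (5), the expected number of revealing edges with a light endpoint is at least $\varepsilon n/2$.

One round of the tester selects any given edge with a light endpoint with probability at least $1/(n\Delta)$. We may couple the round with an independent seed, so that it uses the seed's walks from $u$ and $v$. The selected edge is then revealing with probability at least $\varepsilon/(2\Delta)=\varepsilon^2/(16\alpha^2)$, and in that case the tester sees an odd cycle. The rounds are independent, so all of them fail with probability at most $e^{-2}$. ∎

### 7.3 Testing $H$-colorability

As in [EN22], we first pass to a subgraph of small treedepth. We then bound directly how quickly random walks can move through it.

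A graph has *treedepth* at most $D$ if there is a rooted forest on its vertices, with at most $D$ levels, in which every edge of the graph joins a vertex to one of its ancestors.

**Theorem 7.1** ([DS20] for planar graphs, [HLMR26] in general). *For every proper minor-closed family there is a polynomial $f$ with the following property. For every $G$ in the family and every integer $t\ge1$, there is a random set $X\subseteq V$ such that $\Pr[v\in X]\le1/t$ for all $v$, and $G-X$ always has treedepth at most $f(t)$.*

Let $k=|V(H)|$, and set
$$D=f(\lceil16\alpha/\varepsilon\rceil),\qquad\phi=\frac\varepsilon{16\alpha D},\qquad L=\lceil16\phi^{-4}\rceil,\qquad p=\frac{\phi^L}{2L}.$$
Choose an integer $B=\exp(\mathrm{poly}(1/\varepsilon))$ so large that
$$B\ge\frac{4\ln(2k)}{p\phi^2},\qquad B\ge\frac{24\alpha}{\varepsilon p^D},\qquad(2D+1)B^{2D+1}\Delta e^{-B/\Delta}\le\frac16. \tag{6}$$

> **explore$(v,i)$**
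>
> 1. Make $B$ random neighbor queries at $v$. If $i=0$ or $v$ is isolated, return.
> 2. Repeat $B$ times: run a random walk from $v$ whose length is uniform in $[L]$, and call explore$(u,i-1)$ on its endpoint $u$.
>
> **testColoring**
>
> 1. Call explore$(v,2D)$ on $B$ independent uniform vertices $v$.
> 2. Reject if and only if the graph formed by the edges seen is not $H$-colorable.

This tester is one-sided and makes $L\cdot B^{O(D)}=\exp(\mathrm{poly}(1/\varepsilon))$ queries. For the rest of the section, let $G$ be $\varepsilon$-far from $H$-colorable. Degrees and volumes always refer to $G$.

Theorem 7.1 gives a set $X$ with $\mathrm{vol}(X)\le\varepsilon n/8$. Delete the edges that meet $X$ and the edges between heavy vertices. The resulting spanning subgraph $G_0$ has treedepth at most $D$. Order $V$ so that, in a forest witnessing this, ancestors are larger than their descendants.

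For a spanning subgraph $G'$ of $G_0$, let $C_w$ be the vertex set of the component of $w$ in $G'[\{x:x\preceq w\}]$. The largest vertex of a connected set is an ancestor of all the others. So each vertex lies in at most $D$ of the sets $C_w$.

**Lemma 7.2.** *There is a spanning subgraph $G'$ of $G_0$, missing at most $\varepsilon n/2$ edges of $G$, with the following property. For every $w$ and every $S\subseteq C_w\setminus\{w\}$, at least $\phi\,\mathrm{vol}(S)$ edges of $G'$ join $S$ to $C_w\setminus S$.*

*Proof.* Start with $G'=G_0$. While some pair $(w,S)$ fails the condition, delete the edges between $S$ and $C_w\setminus S$. This removes $S$ from $C_w$ and enlarges no set $C_x$. Hence $\sum_x\mathrm{vol}(C_x)$ drops by at least $\mathrm{vol}(S)$.

This sum is initially at most $2mD$, so the process deletes at most $2\phi mD\le\varepsilon n/8$ edges. The graph $G_0$ was missing at most $3\varepsilon n/8$. ∎

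Fix this $G'$. Each component of $G'[C_w\setminus\{w\}]$ equals $C_y$, where $y$ is its largest vertex. Call these vertices $y$ the *children* of $w$. This defines a forest with at most $D$ levels, in which the subtree of $w$ is $C_w$. Every edge of $G'$ joins a vertex to an ancestor. From now on we use this forest.

Let $Q(u,v)$ be the probability that a random walk in $G$ from $u$, of length uniform in $[L]$, ends at $v$.

**Lemma 7.3.** *If $y$ is a child of $w$, then $Q(y,w)\ge p$ and $Q(w,y)\ge\dfrac{p\phi}2\cdot\dfrac{\mathrm{vol}(C_y)}{\mathrm{vol}(C_w)}$.*

*Proof.* Lemma 7.2, applied to $y$ and $S=C_y\setminus\{y\}$, gives
$$\mathrm{vol}(C_y)\le2\deg(y)/\phi. \tag{7}$$

Let $K=G'[C_y\cup\{w\}]$, and let $m_K\le\mathrm{vol}(C_y)$ be its number of edges. For $S\subseteq C_y$, all edges of $G'$ from $S$ to $C_w\setminus S$ lie in $K$. Lemma 7.2 therefore has two consequences. First, every $x\in C_y$ has at least $\phi\deg(x)$ neighbors in $K$. Second, every cut of $K$ between $y$ and $w$ has at least $\phi\deg(y)\ge\phi^2m_K/2$ edges.

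By Menger's theorem, $K$ contains $j\ge\phi^2m_K/2$ edge-disjoint paths from $y$ to $w$. Splitting a unit flow equally among them shows that the effective resistance between $y$ and $w$ is at most $m_K/j^2$. The commute time equals $2m_K$ times the effective resistance [CRRST96], so it is at most $8\phi^{-4}$. By Markov's inequality, the walk in $K$ from $y$ reaches $w$ within $L$ steps with probability at least $1/2$.

Each such trajectory, stopped at $w$, is at least $\phi^L$ times as likely in $G$ as in $K$. Hence $Q(y,w)\ge\phi^L/(2L)=p$. By reversibility, $Q(w,y)=Q(y,w)\deg(y)/\deg(w)$. The second bound now follows from (7) and $\deg(w)\le\mathrm{vol}(C_w)$. ∎

Let $\sigma$ map the proper ancestors of $w$ to $V(H)$. Consider the edges of $G'$ whose smaller endpoint lies in $C_w$. Let $\mathrm{cost}(w,\sigma)$ be the least number of these edges violated by an extension of $\sigma$ to $C_w$. Note that $\mathrm{cost}(w,\sigma)\le\mathrm{vol}(C_w)$.

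A set $U$ *refutes* $(w,\sigma)$ if every extension violates one of these edges, each of whose endpoints is in $U$ or is a proper ancestor of $w$. A vertex is *explored* if explore is called on it. The next induction resembles sparse sampling for Markov decision processes [KMN02].

**Lemma 7.4.** *Suppose the subtree of $w$ has at most $j+1$ levels, and $\mathrm{cost}(w,\sigma)>j\phi\,\mathrm{vol}(C_w)$. For $i\ge j$, the vertices explored during $\mathrm{explore}(w,i)$ refute $(w,\sigma)$ with probability at least $1/2$.*

*Proof.* We use induction on $j$. Fix a color for $w$, and let $\sigma'$ be the resulting extension of $\sigma$. If $\sigma'$ violates an edge from $w$ to an ancestor, then this edge handles all extensions of $\sigma'$. Otherwise
$$\sum_{y\text{ child of }w}\mathrm{cost}(y,\sigma')>j\phi\,\mathrm{vol}(C_w).$$
This is impossible for $j=0$, which proves the base case.

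For $j\ge1$, call a child $y$ *bad* if $\mathrm{cost}(y,\sigma')>(j-1)\phi\,\mathrm{vol}(C_y)$. The other children contribute at most $(j-1)\phi\,\mathrm{vol}(C_w)$ to the sum. So the subtrees of bad children have total volume at least $\phi\,\mathrm{vol}(C_w)$.

By Lemma 7.3 and induction, each recursive call independently lands on a bad child $y$ and refutes $(y,\sigma')$ with probability at least $p\phi^2/4$. Since $w$ is explored, one such call handles all extensions of $\sigma'$. By a union bound over the colors of $w$ and (6), the failure probability is at most $k\exp(-Bp\phi^2/4)\le1/2$. ∎

*Proof (of Theorem 1.4, part 1).* The costs of the roots sum to more than $\varepsilon n/2$. The roots $w$ of cost at most $D\phi\,\mathrm{vol}(C_w)$ contribute at most $\varepsilon n/8$. A root $w$ has cost at most $\alpha|C_w|$, so the trees of the remaining roots contain at least $\varepsilon n/(4\alpha)$ vertices.

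Suppose a trial starts in one of these trees. By Lemma 7.3, with probability at least $p^D$, the first recursive calls climb from parent to parent and reach the root with $i\ge D$. By Lemma 7.4, the root is then refuted with probability at least $1/2$. So each of the $B$ trials succeeds with probability at least $\varepsilon p^D/(8\alpha)$. By (6), with probability at least $1-e^{-3}$, the explored vertices induce a subgraph of $G'$ that is not $H$-colorable.

Every edge of this subgraph has a light endpoint. A call at a light vertex misses one of its edges with probability at most $\Delta e^{-B/\Delta}$. There are at most $(2D+1)B^{2D+1}$ calls. By (6), the tester sees the whole subgraph except with probability $1/6$. It rejects with probability at least $1-e^{-3}-1/6>2/3$. ∎

## 8 The lower bound: hiding a secret in a minor-free graph

### 8.1 A weighted system of constraints

Let $q$ be a power of two, and let $r,D,M$ be positive integers with $2rD\le q$. Take the complete $q$-ary tree of depth $D$. The children of a node $z$ are written $z\xi$, for $\xi\in\mathbb F_q$.

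A *labeling* gives each node $z$ a value $y_z\in\mathbb F_q$. It is *consistent* at an internal node $z$ if there is a polynomial $f$ of degree at most $r$, whose coefficient in degree $r$ is $y_z$, such that $y_{z\xi}=f(\xi)$ for all $\xi$. This is a form of Shamir's secret sharing [Sha79].

For $s\in\mathbb F_q$, label the root with $s$. Then label the tree downwards, choosing the $r$ lower coefficients at each internal node uniformly and independently. Let $\mathcal D_s$ be the distribution of the resulting vector of leaf labels.

**Claim 8.1.** *On any set of fewer than $(r+1)^D$ leaves, the marginal of $\mathcal D_s$ does not depend on $s$.*

*Proof.* We use induction on the depth. At depth zero the set is empty. In general, at most $r$ children of the root have $(r+1)^{D-1}$ or more of the chosen leaves below them. By interpolation, the labels of these children are uniform and independent, whatever $s$ is.

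Given the labels of all the children, the subtrees are independent. By induction, the chosen leaves below any other child have a distribution that does not depend on that child's label. ∎

A vector $x$ of leaf values defines one constraint on $y$ at each node.

- At a leaf $z$, we require $y_z=x_z$.
- At an internal node, we require consistency. The constraint at the root also requires its label to be $0$.

A node $z$ at depth $i$ has weight $M_z=Mq^{D-i}$. Thus every level has total weight $Mq^D$. If $x$ is in the support of $\mathcal D_0$, all the constraints can be satisfied.

**Claim 8.2.** *If $x$ is in the support of $\mathcal D_1$, then every labeling violates constraints of total weight at least $Mq^D/2$.*

*Proof.* Let $y^*$ be a labeling that generates $x$ from the root label $1$, and let $y$ be any labeling. At depth $i$, let $a_i$ be the fraction of nodes with $y_z\ne y^*_z$, and let $b_i$ be the fraction whose constraint $y$ violates. We must show that $\sum_ib_i\ge1/2$. We may assume $b_0=0$, and then $a_0=1$.

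Suppose $y$ is consistent at $z$ and $y_z\ne y_z^*$. The two polynomials at $z$ are distinct, so they agree at no more than $r$ children. Hence
$$a_{i+1}\ge(1-r/q)(a_i-b_i)\ge a_i-b_i-r/q.$$
At the leaves, $b_D=a_D$. Summing gives $\sum_ib_i\ge1-rD/q\ge1/2$. ∎

### 8.2 From constraints to graphs

**Lemma 8.3.** *For every non-bipartite $H$ there are constants $C$ and $t$ with the following property. For all parameters as above, one can assign to each $x$ a simple $K_t$-minor-free graph $G_x$, planar if $H=K_3$, such that:*

- *(a) All $G_x$ have the same vertex set, of size at most $Mq^{D+C}$. The adjacency list of each vertex depends on at most one coordinate of $x$.*
- *(b) If the constraints can all be satisfied, then $G_x$ is $H$-colorable.*
- *(c) If every labeling violates weight at least $\omega$, then every map $V(G_x)\to V(H)$ violates at least $\omega$ edges.*

The two cases start in the same way. Encode each $y_z$ by $\log_2q$ Boolean variables, called the *port* of $z$. The constraint at $z$ can be checked in time $q^{O(1)}$. So it is expressed by a CNF formula $F_z$ of size $q^{O(1)}$, on the ports of $z$ and its children and on private, existentially quantified variables. We may assume that every clause has two or three distinct variables. At a leaf, each required literal $\lambda$ is enforced by $(\lambda\vee u)\wedge(\lambda\vee\neg u)$, with a fresh variable $u$.

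Give each node a disc, with its own port and the ports of its children on disjoint boundary arcs. Glue the disc of each child to that of its parent along their common port. The gluing follows a tree, so the result is a disc. It therefore suffices to remove crossings inside each disc separately.

*Proof (of Lemma 8.3 for $H=K_3$).* An *equality gadget* is $K_4$ minus an edge. It forces its two nonadjacent vertices to have the same color.

Apply the standard reduction from 3SAT to 3-coloring to $F_z$. It produces a palette triangle (true, false, neutral) and a vertex for each variable. Relative to the palette, the colorings of the variable vertices that extend to proper colorings are exactly the satisfying assignments. Add three vertices to every port. In each of the at most two graphs that use the port, tie these three vertices to the palette by equality gadgets.

Draw the graph of $z$ in its disc, with the port vertices on their arcs. Remove the crossings with the crossover gadget of Garey, Johnson and Stockmeyer [GJS76]. This is a planar graph with four terminals on its outer face. A coloring of its terminals extends if and only if opposite terminals have equal colors. We obtain a planar graph $\Gamma_z$ of size $q^{O(1)}$ that permits the same colorings of the ports.

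Replace each edge $uv$ of $\Gamma_z$ by $M_z$ parallel copies of the following graph: a fresh vertex $u'$, an equality gadget between $u$ and $u'$, and the edge $u'v$. If $u$ and $v$ have different colors, all copies can be properly colored. If they have the same color, every copy contains a violated edge. Let $G_x$ be the union of the resulting graphs. It is simple and planar.

For (a), reserve a fixed block of ids for each leaf, and leave unused ids isolated. The coordinate $x_z$ affects only this block and the port of $z$. The number of vertices is at most $\sum_zM_zq^{O(1)}=(D+1)Mq^{D+O(1)}$, and $D<q$.

For (b), color all palettes in the same way.

For (c), take any map to the three colors. Read a port bit as true when it has the color of the "true" vertex of its port. If the resulting labeling violates the constraint at $z$, then $\Gamma_z$ has a monochromatic edge. This gives $M_z$ violated edges of $G_x$, and different nodes give disjoint sets of edges. ∎

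For general $H$ we need a result from universal algebra. A graph is a *core* if all its endomorphisms are automorphisms. The power $H^j$ has vertex set $V(H)^j$, and two tuples are adjacent when they are adjacent in every coordinate. The following is the algebraic form of the Hell–Nešetřil theorem.

**Theorem 8.4** (Bulatov [Bul05]; see also [BJ01]). *Let $H$ be a non-bipartite loopless core. There are disjoint nonempty sets $A_0,A_1\subseteq V(H)$ with the following property. For every $j$ and every homomorphism $g:H^j\to H$ satisfying $g(a,\dots,a)=a$ for all $a$, there is an $i\in[j]$ such that*
$$g(A_{e_1}\times\dots\times A_{e_j})\subseteq A_{e_i}\qquad\text{for all }e\in\{0,1\}^j.$$

*Proof (of Lemma 8.3 for general $H$).* Replacing $H$ by its core does not change the least number of violated edges in any graph. So assume that $H$ is a core on $k$ vertices. Fix $c_0\in A_0$ and $c_1\in A_1$.

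Draw the variable–clause incidence graph of each $F_z$ in its disc. Remove the crossings with Lichtenstein's crossover [Lic82]. This is a planar formula, with clauses of size two or three, that expresses the equality of opposite pairs among four variables on its outer face. The leaf formulas need no crossovers. The whole formula now has a planar incidence graph.

Create a vertex for each variable, and an *apex* vertex $\hat a$ for each $a\in V(H)$. For a clause, list its $j\in\{3,7\}$ satisfying assignments as the rows of a matrix, writing $c_0$ and $c_1$ for $0$ and $1$. Each column is a vertex of $H^j$. The columns are distinct and non-constant. Any two of them agree in some row, so they are nonadjacent.

The gadget of the clause is a copy of $H^j$ in which each column is identified with the vertex of its variable. In addition, $\hat a$ is joined to $(b,\dots,b)$ whenever $ab\in E(H)$. The graph $G_x$ has $M_z$ such gadgets for each clause of $F_z$. They share only variable vertices and apices, and they are edge-disjoint.

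Replacing each clause node of the incidence graph by a clique on its variables gives a planar graph. Without its apices, $G_x$ is a subgraph of a clique-sum of this planar graph and graphs on at most $k^7$ vertices. Hence $G_x$ has no $K_t$ minor for $t=k^7+k+1$.

For (a), the count is as before. The number and sizes of the clauses do not depend on $x$. We can therefore give the constant tuples fixed ids, and then the lists of the apices do not depend on $x$. The coordinate $x_z$ affects only the lists of non-apex vertices in the gadgets of the leaf $z$.

For (b), take a satisfying assignment and map $\hat a$ to $a$. Color each gadget by projecting onto the row that the assignment selects.

For (c), take any map $g:V(G_x)\to V(H)$. Read a variable as true when its color lies in $\{g(\hat a):a\in A_1\}$. Suppose that some gadget has no violated edge. Then $\sigma(a)=g(a,\dots,a)$ defines an endomorphism of $H$, which must be an automorphism. The neighborhood of $g(\hat a)$ contains that of $\sigma(a)$. This forces $g(\hat a)=\sigma(a)$, since otherwise folding $\sigma(a)$ onto $g(\hat a)$ would give a non-surjective endomorphism.

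Now apply Theorem 8.4 to $\sigma^{-1}\circ g$ on this copy of $H^j$. It shows that the values read from the variables form a row of the matrix, so the clause is satisfied. If the labeling read from the ports violates the constraint at $z$, then some clause of $F_z$ is false. Each of the $M_z$ gadgets of that clause then has a violated edge. ∎

### 8.3 Proofs of the lower bounds

Given $n\ge q^{D+C}$, put $M=\lfloor n/q^{D+C}\rfloor$, and pad $G_x$ to $n$ vertices with isolated vertices. For $x\sim\mathcal D_0$, the graph is $H$-colorable. For $x\sim\mathcal D_1$, Claim 8.2 and Lemma 8.3 show that every map violates at least $Mq^D/2>n/(4q^C)$ edges.

By part (a) of Lemma 8.3, each graph query can be answered by reading one coordinate of $x$. Fix the coins of an algorithm that makes fewer than $(r+1)^D$ queries. The probability of a given sequence of reads is the probability that a fixed set of fewer than $(r+1)^D$ coordinates takes given values. By Claim 8.1, this is the same under $\mathcal D_0$ and $\mathcal D_1$. So the acceptance probabilities are equal, and
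$$\text{testing with }\varepsilon\le1/(4q^C)\text{ needs at least }(r+1)^D\text{ queries.} \tag{8}$$

*Proof (of Theorem 1.4, part 2).* Let $q$ be the largest power of two with $4q^C\le1/\varepsilon$. Take $r=1$ and $D=q/2$. Then (8) gives $2^{q/2}=\exp(\Omega(\varepsilon^{-1/C}))$ queries, for every $n\ge q^{D+C}$. ∎

*Proof (of Theorem 1.5).* Fix an integer $j$ with $1/(j+1)<\gamma$. For $D$ a large power of two, take $r=D^j$, $q=2D^{j+1}$ and $n=q^{D+C}$. Then $4q^C\le(\log n)^{C'}$ for a constant $C'$ depending on $j$. The bound (8) is at least $D^{jD}=n^{j/(j+1)-o(1)}\ge n^{1-\gamma}$. The last statement of the theorem follows by applying the first with $\gamma/2$, since $d<n$. ∎

## References

[BJ01] A. Bulatov, P. Jeavons. Algebraic structures in combinatorial problems. Technical report, TU Dresden, 2001.

[BDKY15] I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin. Disorder, entropy and harmonic functions. *Ann. Probab.*, 2015.

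[BKN16] J. Babu, A. Khoury, I. Newman. Every property of outerplanar graphs is testable. RANDOM 2016.

[BOT02] A. Bogdanov, K. Obata, L. Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. FOCS 2002.

[Bro97] A. Broder. On the resemblance and containment of documents. Compression and Complexity of Sequences, 1997.

[BSS08] I. Benjamini, O. Schramm, A. Shapira. Every minor-closed property of sparse graphs is testable. STOC 2008.

[Bul05] A. Bulatov. $H$-coloring dichotomy revisited. *Theoret. Comput. Sci.*, 2005.

[Cha23] Y.-J. Chang. Efficient distributed decomposition and routing algorithms in minor-free networks and their applications. arXiv:2304.04699.

[CMOS11] A. Czumaj, M. Monemizadeh, K. Onak, C. Sohler. Planar graphs: random walks and bipartiteness testing. FOCS 2011. arXiv:1407.2109.

[CRRST96] A. Chandra, P. Raghavan, W. Ruzzo, R. Smolensky, P. Tiwari. The electrical resistance of a graph captures its commute and cover times. *Comput. Complexity*, 1996.

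[CS19] A. Czumaj, C. Sohler. A characterization of graph properties testable for general planar graphs with one-sided error. FOCS 2019. arXiv:1909.10647.

[DS20] Z. Dvořák, J.-S. Sereni. On fractional fragility rates of graph classes. *Electron. J. Combin.*, 2020. arXiv:1907.12634.

[EN22] L. Esperet, S. Norin. Testability and local certification of monotone properties in minor-closed classes. ICALP 2022. arXiv:2202.00543.

[Fei25] Y. Fei. Unbounded-width CSPs are untestable in a sublinear number of queries. arXiv:2510.27012.

[GJS76] M. Garey, D. Johnson, L. Stockmeyer. Some simplified NP-complete graph problems. *Theoret. Comput. Sci.*, 1976.

[GR99] O. Goldreich, D. Ron. A sublinear bipartiteness tester for bounded degree graphs. *Combinatorica*, 1999.

[HKNO09] A. Hassidim, J. Kelner, H. Nguyen, K. Onak. Local graph partitions for approximation and testing. FOCS 2009.

[HLMR26] J. Hodor, H. La, P. Micek, C. Rambaud. Centered colorings and weak coloring numbers in minor-closed graph classes. arXiv:2603.13097.

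[HN90] P. Hell, J. Nešetřil. On the complexity of $H$-coloring. *J. Combin. Theory Ser. B*, 1990.

[HOQRS17] J. van den Heuvel, P. Ossona de Mendez, D. Quiroz, R. Rabinovich, S. Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor. *European J. Combin.*, 2017. arXiv:1602.09052.

[KLS26] A. Kumar, A. Lahiri, C. Seshadhri. Reducing the randomness in partition oracles for bounded degree minor-free graphs. arXiv:2605.23509.

[KMN02] M. Kearns, Y. Mansour, A. Ng. A sparse sampling algorithm for near-optimal planning in large Markov decision processes. *Machine Learning*, 2002.

[KPR93] P. Klein, S. Plotkin, S. Rao. Excluded minors, network decomposition, and multicommodity flow. STOC 1993.

[KSS21] A. Kumar, C. Seshadhri, A. Stolman. Random walks and forbidden minors III: $\mathrm{poly}(d\varepsilon^{-1})$-time partition oracles for minor-free graph classes. FOCS 2021. arXiv:2102.00556.

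[KV83] V. Kaimanovich, A. Vershik. Random walks on discrete groups: boundary and entropy. *Ann. Probab.*, 1983.

[KY03] H. Kierstead, D. Yang. Orderings on graphs and game coloring number. *Order*, 2003.

[Lic82] D. Lichtenstein. Planar formulae and their uses. *SIAM J. Comput.*, 1982.

[LR15] R. Levi, D. Ron. A quasi-polynomial time partition oracle for graphs with an excluded minor. *ACM Trans. Algorithms*, 2015.

[LS21] R. Levi, N. Shoshan. Testing Hamiltonicity (and other problems) in minor-free graphs. arXiv:2102.11728.

[Mad67] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.*, 1967.

[PY26] P. Peng, K. Yu. Testing induced-subgraph freeness in outerplanar graphs under the random-neighbor oracle. arXiv:2609.39656.

[Sha79] A. Shamir. How to share a secret. *Commun. ACM*, 1979.
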